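\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eqr}[1]{(\ref{#1})}

\begin{document}

\title[A sharp strong maximum principle]{A sharp strong maximum principle for mean curvature flow with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two integral Brakke flows of hypersurfaces are disjoint if almost all of their time slices meet in a set of zero codimension two measure. The result is sharp, is local, and assumes nothing about the singularities. It comes from a growth bound for the Ornstein-Uhlenbeck potential of the difference of two heat kernels, which also shows that a contact without overlap cannot be perturbed away.
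\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow moves a hypersurface in $\RR^{n+1}$ by its mean curvature vector, and Brakke flows, \cite{B}, continue this motion through singularities. This paper is about how two such flows can meet.

For smooth flows the answer is classical. Near a point of tangency, one flow is a graph over the other and the height solves a linear parabolic equation. After rescaling, this equation is modeled on the Ornstein-Uhlenbeck operator $\cL=\Delta-\frac12\langle x,\nabla\,\cdot\,\rangle$, whose only eigenfunctions in Gaussian $L^2$ with a sign are the constants. Correspondingly, two smooth flows that meet either coincide or cross. Frequency bounds for $\cL$, such as the sharp ones of Colding and Minicozzi, \cite{CM1}, make linearizations of this kind effective near cylindrical singularities. At a general singularity there is no graph to linearize: the tangent flows may be singular, non-unique, and of higher multiplicity. We will see that the classical conclusion survives anyway.

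Let $\cM^1=\{\mu^1_t\}$ and $\cM^2=\{\mu^2_t\}$ be $n$-dimensional integral Brakke flows in $\Omega\times(a,b]$, where $\Omega\subset\RR^{n+1}$ is open and $n\geq1$. The support $\spt\cM^i$ is the closure in $\Omega\times(a,b]$ of $\bigcup_t\spt\mu^i_t\times\{t\}$. Set
\begin{align}
Z_t=\spt\mu^1_t\cap\spt\mu^2_t\, .
\end{align}
The main result is:

\begin{Thm}\label{t:main}
If $\cH^{n-1}(Z_t)=0$ for almost every $t$, then $\spt\cM^1\cap\spt\cM^2=\emptyset$.
\end{Thm}

Nothing is assumed about the singular sets, the multiplicities, or the initial and boundary data, and neither flow is assumed to lie on one side of the other. The exponent $n-1$ is sharp in every dimension, and zero measure cannot be weakened to locally finite measure.

For flows that do not move, this is a question about minimal hypersurfaces with a long history. Simon, \cite{Si}, proved a strong maximum principle for area minimizing hypersurfaces, and Solomon and White, \cite{SW}, proved one for stationary varifolds when one of the two is smooth. Ilmanen, \cite{I2}, showed that two stationary integral varifolds cannot meet in a non-empty set of zero $\cH^{n-2}$ measure. The sharp exponent $n-1$ is due to Wickramasekera, \cite[Theorem 19.1]{Wi}, who deduced it from his regularity theory for stable varifolds. Theorem \ref{t:main} is the parabolic version of his theorem. It contains the Euclidean case of that theorem, and its proof uses no regularity theory.

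For moving hypersurfaces, the avoidance principle and its localized form, both due to Ilmanen, keep flows apart once they are disjoint; see \cite{I1}, \cite{HW}, \cite{CCMS1}. Differential inequalities for the distance between disjoint sheets or flows are in \cite{BK} and \cite{CM2}. Lee and Payne, \cite{LP}, studied flows that are allowed to intersect. They treated pairs of smooth flows, and also the intersection of a smooth flow with a weak flow under hypotheses on its singularities. For two weak flows, they pointed out the difficulty that the flows might change sides through their singular sets.

Theorem \ref{t:main} shows that contact is never confined to small singular sets:

\begin{Cor}\label{c:regular}
Suppose that the singular sets of $\cM^1$ and $\cM^2$ have $\cH^{n-1}$-null slices at almost every time. If the supports meet at $(x_0,t_0)$, then every set $B_r(x_0)\times(t_0-r^2,t_0)$ contains a common point where both flows are smooth.
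\end{Cor}

The proof is quantitative, and it gives a stronger statement about limits. We say that Brakke flows $\cM_j$ converge to $\cM$ if their masses are locally uniformly bounded and $\mu_{j,t}\to\mu_t$ as Radon measures for almost every $t$. For $X=(x_0,t_0)$ and $t<t_0$, let
\begin{align}
\Phi_X(x,t)=\left(4\pi(t_0-t)\right)^{-\frac n2}\,\e^{-\frac{|x-x_0|^2}{4(t_0-t)}}\, .
\end{align}
The largest measure below both $\mu^1_t$ and $\mu^2_t$ is denoted by $\mu^1_t\wedge\mu^2_t$.

\begin{Thm}\label{t:stable}
Suppose that integral Brakke flows $\cM^i_j$ converge to $\cM^i$ for $i=1,2$, and let $Z_{j,t}$ be the intersection of the supports of the time slices of $\cM^1_j$ and $\cM^2_j$. Suppose that $X=(x_0,t_0)$ is in $\spt\cM^1\cap\spt\cM^2$, that $\bar B_{3r}(x_0)\times[t_0-r^2,t_0]\subset\Omega\times(a,b]$, and that
\begin{align}\label{e:small}
\int_{t_0-r^2}^{t_0}\cH^{n-1}\left(Z_{j,t}\cap\bar B_r(x_0)\right)dt\to0\, .
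\end{align}
Then there is a constant $C$ so that, for almost every $t\in(t_0-r^2,t_0)$,
\begin{align}\label{e:overlap}
\int_{B_r(x_0)}\Phi_X\,d(\mu^1_t\wedge\mu^2_t)\geq1-C\,\e^{-\frac{r^2}{5(t_0-t)}}\, .
\end{align}
In particular, $\cH^n(Z_t)>0$ for almost every $t<t_0$ close to $t_0$.
\end{Thm}

Here, and below, time integrals of Hausdorff measures are upper integrals. The conclusion \eqr{e:overlap} says that the two limits have at least one full sheet in common at $X$. Thus, if two flows meet without overlapping, then all nearby pairs of flows intersect in a set of definite size. Compare \cite[Lemma B.2]{CCMS2}, where smooth crossings are shown to persist. Applying Theorem \ref{t:stable} to rescalings gives a scale-invariant lower bound:

\begin{Cor}\label{c:density}
Suppose that $(x_0,t_0)$ is in both supports and that the rescalings of the two flows about it at scales $r_j\to0$ converge to tangent flows. If the supports of these at time $-1$ meet in a set of zero $\cH^n$ measure, then
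\begin{align}\label{e:density}
\liminf_{j\to\infty}\;r_j^{-n-1}\int_{t_0-r_j^2}^{t_0}\cH^{n-1}\left(Z_t\cap\bar B_{r_j}(x_0)\right)dt>0\, .
\end{align}
The same holds with $r_j\to\infty$, and any center, for the blow-downs of two non-zero ancient flows in $\RR^{n+1}$ with uniformly bounded area ratios.
\end{Cor}

\vskip2mm
The model for the argument is the following identity for a solution $u$ of the heat equation on $\RR^n$ with regular nodal set. If $G$ is the backward heat kernel and $\tau$ is backward time, then
\begin{align}\label{e:model}
\frac{d}{d\tau}\int|u|\,G=2\int_{\{u=0\}}|\nabla u|\,G\, .
\end{align}
Elliptic identities of this type give lower bounds for nodal sets; see \cite{D}, \cite{SZ}. We need a substitute for $\int|u|\,G$ when there is no function $u$. We put a backward heat kernel on each flow, view their difference as a charge in $\RR^{n+1}$, and take the energy $I$ of its potential for the Ornstein-Uhlenbeck operator. Section \ref{s:growth} shows that $I$ can grow only where the two flows come together at an angle. The kernels are constructed in Section \ref{s:kernel}. Section \ref{s:angle} bounds the angle term by $\cH^{n-1}(Z_t)$, and Section \ref{s:lower} combines these. From \cite{CM1} we take the approach of controlling growth by a sharp differential inequality for $\cL$, but none of its theorems is needed.

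\section{The growth bound for $I$}\label{s:growth}

From here on, $\tau=-t$ is used as the time variable and
\begin{align}
\Phi(x,\tau)=(4\pi\tau)^{-\frac n2}\,\e^{-\frac{|x|^2}{4\tau}}\quad\text{ on }\RR^{n+1}\times(0,\infty)\, .
\end{align}
The normalization is the $n$-dimensional one, so that
\begin{align}\label{e:Phi}
\partial_\tau\Phi=\Delta\Phi+\frac{\Phi}{2\tau}\quad\text{ and }\quad\nabla^2\Phi=\frac{\nabla\Phi\otimes\nabla\Phi}{\Phi}-\frac{\Phi}{2\tau}\,\mathrm{Id}\, .
\end{align}
Matrices are given the Hilbert-Schmidt inner product. For a signed measure $w$, define
\begin{align}\label{e:defI}
I_R(w,\tau)=\sup\left\{\left(\int v\,dw\right)^2\;\Big|\;v\in C^\infty_c(B_R)\, ,\ \int|\nabla v|^2\,\Phi(\cdot,\tau)\,dx\leq1\right\}\, .
\end{align}
If $w$ is a smooth function, then its \emph{potential} $\phi$ is the solution of
\begin{align}\label{e:potential}
\Delta\phi-\frac{1}{2\tau}\langle x,\nabla\phi\rangle=-\frac{w}{\Phi}\ \text{ in }B_R\, ,\qquad\phi=0\ \text{ on }\partial B_R\, .
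\end{align}
Equivalently, $\dv(\Phi\nabla\phi)=-w$. Hence, $I_R(w,\tau)=\int_{B_R}|\nabla\phi|^2\,\Phi=\int_{B_R}\phi\,w$.

We begin with a weighted form of Reilly's formula, \cite{R}.

\begin{Lem}\label{l:reilly}
If $\phi$ is smooth on $\bar B_R$ and vanishes on $\partial B_R$, then
\begin{align}
\int_{B_R}\left(|\nabla^2\phi|^2-(\Delta\phi)^2\right)\Phi\leq\int_{B_R}\left(|\nabla\phi|^2\,\partial_\tau\Phi-\frac{\langle\nabla\Phi,\nabla\phi\rangle^2}{\Phi}\right)\, .
\end{align}
\end{Lem}

\begin{proof}
The vector field
\begin{align}
Y=\Phi\left(\nabla^2\phi\,(\nabla\phi)-\Delta\phi\,\nabla\phi\right)+\langle\nabla\Phi,\nabla\phi\rangle\nabla\phi-|\nabla\phi|^2\,\nabla\Phi
\end{align}
has divergence
\begin{align}
\dv Y=\left(|\nabla^2\phi|^2-(\Delta\phi)^2\right)\Phi+\nabla^2\Phi(\nabla\phi,\nabla\phi)-|\nabla\phi|^2\,\Delta\Phi\, .
\end{align}
On $\partial B_R$, the gradient of $\phi$ is radial and $\Delta\phi=\phi_{rr}+\frac nR\,\phi_r$. The normal components of the last two terms in $Y$ cancel there, leaving $\langle Y,\partial_r\rangle=-\frac nR\,\Phi\,\phi_r^2\leq0$. Now use the divergence theorem and \eqr{e:Phi}.
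\end{proof}

The next lemma is the heart of the proof.

\begin{Lem}\label{l:growth}
Let the functions $w$, $F$ and the symmetric matrix $N$ be smooth in $(x,\tau)$, with spatial support in a compact subset of $B_R$. If
\begin{align}\label{e:FP}
\partial_\tau w=\Delta w-\sum_{k,l}\partial_k\partial_lN_{kl}+F\, ,
\end{align}
then $I(\tau)=I_R(w(\cdot,\tau),\tau)$ and the potential $\phi$ of $w$ satisfy
\begin{align}\label{e:growth}
I'\leq\int\frac{|N|^2-w^2}{\Phi}+2\int F\,\phi\, .
\end{align}
\end{Lem}

\begin{proof}
Differentiate $I=2\int\phi\,w-\int|\nabla\phi|^2\,\Phi$. The terms with $\partial_\tau\phi$ cancel by \eqr{e:potential}, so
\begin{align}\label{e:Iprime}
I'=\int\left(2\,w\,\Delta\phi-2\,\langle N,\nabla^2\phi\rangle+2\,F\phi-|\nabla\phi|^2\,\partial_\tau\Phi\right)\, .
\end{align}
Squaring $w+\Phi\,\Delta\phi=-\langle\nabla\Phi,\nabla\phi\rangle$ gives
\begin{align}
2\,w\,\Delta\phi=\frac{\langle\nabla\Phi,\nabla\phi\rangle^2}{\Phi}-\frac{w^2}{\Phi}-(\Delta\phi)^2\,\Phi\, .
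\end{align}
We also have $-2\,\langle N,\nabla^2\phi\rangle\leq\frac{|N|^2}{\Phi}+|\nabla^2\phi|^2\,\Phi$. Insert both in \eqr{e:Iprime} and apply Lemma \ref{l:reilly}.
\end{proof}

When $F=0$ and $|N|\leq|w|$, the lemma says that the frequency $\tau I'/I$ is at most zero. The inequality $|N|\leq|w|$ is a borderline case of the Cordes condition, \cite{C}. Codimension one will enter through the fact that the projection onto a normal line has norm one. Lemma \ref{l:growth} can be viewed as a dual, parabolic, form of the argument that Choi and Wang, \cite{CW}, used to bound the first eigenvalue of an embedded minimal hypersurface.

\section{Heat kernels on a Brakke flow}\label{s:kernel}

We first recall the definition and the standard facts that will be used; see \cite{B}, \cite{I1}, \cite{E}, \cite{Wh}. An integral Brakke flow is a family of Radon measures $\mu_t$ with the following properties. For almost every $t$, the measure $\mu_t$ is the weight of an integral $n$-varifold with a mean curvature vector $H$. This means that
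\begin{align}\label{e:firstvar}
\int\dv_PY\,d\mu_t=-\int\langle H,Y\rangle\,d\mu_t
\end{align}
for compactly supported $C^1$ vector fields $Y$. Here $\nu$ is a unit normal, $P=\mathrm{Id}-\nu\otimes\nu$, and $\dv_PY=\tr(P\,\nabla Y)$. The function $1+|H|^2$ is locally integrable for $d\mu_t\,dt$. Finally, for $C^1$ functions $\psi\geq0$ with compact spatial support and $t_1<t_2$,
\begin{align}
\int\psi\,d\mu_{t_2}-\int\psi\,d\mu_{t_1}\leq\int_{t_1}^{t_2}\!\!\int\left(\partial_t\psi+\langle H,\nabla\psi\rangle-|H|^2\,\psi\right)d\mu_t\,dt\, .
\end{align}
We need three facts:
\begin{enumerate}
\item[(B1)] The mean curvature of an integral varifold is normal almost everywhere, \cite[5.8]{B}.
\item[(B2)] Huisken's monotonicity formula, \cite{H}, holds with weights. If $u\geq0$ is $C^2$ with compact spatial support, $X=(x_0,t_0)$, and $t_1<t_2<t_0$, then
\begin{align*}
\int u\,\Phi_X\,d\mu_{t_2}-\int u\,\Phi_X\,d\mu_{t_1}\leq\int_{t_1}^{t_2}\!\!\int\left(\partial_tu-\tr(P\,\nabla^2u)\right)\Phi_X\,d\mu_t\,dt\, .
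\end{align*}
\item[(B3)] The area ratios are bounded on compact subsets of $\Omega\times(a,b]$ in terms of local mass bounds. For $u$ as in (B2), $\int u\,\Phi_X\,d\mu_t\to\Theta(X)\,u(X)$ as $t\uparrow t_0$, and the Gaussian density $\Theta(X)$ is at least one when $X\in\spt\cM$.
\end{enumerate}

We now return to backward time. Points are written as $(x,\tau)$, and $\mu_\tau$ denotes the measure at time $t=-\tau$. We call a flow \emph{$\Lambda$-normalized} if its domain contains $\bar B_3\times\{0\leq\tau\leq1\}$ and
\begin{align}\label{e:area}
\mu_\tau(B_s(x)\cap B_3)\leq\Lambda\,s^n\quad\text{ for all }x\in\RR^{n+1}\, ,\ s>0\, ,\ 0\leq\tau\leq1\, .
\end{align}

The next lemma constructs a backward heat kernel, absorbed at $\partial B_1$, from any point of the support. We do not need it to be unique. The proof is the usual duality argument for representing measures.

\begin{Lem}\label{l:kernel}
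Let $\cM$ be $\Lambda$-normalized and let $X=(x_0,\tau_0)\in\spt\cM$ have $|x_0|\leq\frac1{100}$ and $0\leq\tau_0<1$. There are a measurable function $h$ with $0\leq h\leq1$, vanishing for $x\notin B_1$, and a measure $\kappa\geq0$ on $\partial B_1\times(\tau_0,1)$ of mass at most one, so that $p_\tau=h\,\Phi_X\,\mu_\tau$ satisfies
\begin{align}\label{e:kerneleq}
\partial_\tau p=\Delta p-\sum_{k,l}\partial_k\partial_l(\nu_k\nu_l\,p)-\kappa
\end{align}
as distributions on $\RR^{n+1}\times(\tau_0,1)$. Moreover, for almost every $\tau\in(\tau_0,1)$,
\begin{align}\label{e:mass}
1-C_n\,\e^{-\frac1{5\tau}}\leq p_\tau(B_1)\leq1\, .
\end{align}
\end{Lem}

\begin{proof}
Let $\Gamma=(\partial B_1\times[\tau_0,1])\cup(\bar B_1\times\{1\})$, and let $m$ be the finite measure $\Phi_X\,d\mu_\tau\,d\tau$ on $B_1\times(\tau_0,1)$. For a smooth function $\varphi$ on $\RR^{n+1}\times\RR$, set $L\varphi=\partial_\tau\varphi+\tr(P\,\nabla^2\varphi)$. We claim that
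\begin{align}\label{e:ABP}
\varphi(X)\leq\max_\Gamma\varphi+\int(-L\varphi)_+\,dm\, .
\end{align}
Given $c>\max_\Gamma\varphi$ and $\delta>0$, choose a smooth convex function $\gamma$ that vanishes on $(-\infty,c]$ and has $0\leq\gamma'\leq1$ and $\gamma(s)\geq s-c-\delta$. On $\bar B_1\times[\tau_0,1]$, the function $u=\gamma(\varphi)$ vanishes near $\Gamma$, so it extends by zero outside $B_1$. Convexity gives $-Lu\leq(-L\varphi)_+$. By (B2) and (B3),
\begin{align}
\varphi(X)-c-\delta\leq u(X)\leq\Theta(X)\,u(X)\leq\int(-L\varphi)_+\,dm\, ,
\end{align}
which proves \eqr{e:ABP}.

Consider the sublinear functional $q(f,g)=\max_\Gamma f+\int g_+\,dm$ on $C(\Gamma)\times L^1(m)$. Applying \eqr{e:ABP} to $\pm\varphi$ shows that $(\varphi|_\Gamma,-L\varphi)\mapsto\varphi(X)$ is a well defined linear functional on a subspace, and that it is bounded above by $q$. The Hahn-Banach theorem extends it to the whole space with the same bound. This bound forces the extension to be given by a probability measure $\bar\kappa$ on $\Gamma$ and a function $h\in L^\infty(m)$ with $0\leq h\leq1$. Thus, for all smooth $\varphi$,
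\begin{align}\label{e:dynkin}
\varphi(X)=\int_\Gamma\varphi\,d\bar\kappa-\int_{\tau_0}^1\!\int L\varphi\,dp_\tau\,d\tau\, .
\end{align}
Taking $\varphi$ with compact support in $\RR^{n+1}\times(\tau_0,1)$ gives \eqr{e:kerneleq}, where $\kappa$ is the restriction of $\bar\kappa$. Taking $\varphi$ to depend only on $\tau$ gives $p_s(B_1)=1-\bar\kappa(\{\tau\leq s\})$ for almost every $s\in(\tau_0,1)$.

It remains to bound $\bar\kappa(\{\tau\leq s\})$. For a unit vector $\omega$, the function
\begin{align}
\varphi=\exp\left(\frac{\langle\omega,x-x_0\rangle}{2s}-\frac{\tau-\tau_0}{4s^2}\right)
\end{align}
has $L\varphi\leq0$, so \eqr{e:dynkin} gives $\int\varphi\,d\bar\kappa\leq1$. If $\tau\leq s$ and $\langle\omega,x\rangle\geq\frac{99}{100}$, then $\varphi\geq\e^{\frac1{5s}}$. Covering $\partial B_1$ by $C_n$ such caps gives \eqr{e:mass}.
\end{proof}

\section{The angle between nearby tangent planes}\label{s:angle}

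This section concerns a single time slice. Fix a smooth radial function $\chi$ with integral one that is positive on $B_1$ and zero elsewhere. Set
\begin{align}
\chi_\epsilon(x)=\epsilon^{-n-1}\chi(x/\epsilon)\quad\text{ and }\quad k_\epsilon=\chi_\epsilon*\chi_\epsilon\, .
\end{align}
Then $k_\epsilon$ vanishes outside $B_{2\epsilon}$ and $k_\epsilon\geq c_n\,\epsilon^{-n-1}$ on $B_\epsilon$. The sine of the angle between the tangent planes at $x$ and $y$ is
\begin{align}
S(x,y)=\sqrt{1-\langle\nu_x,\nu_y\rangle^2}=|P_y\,\nu_x|\, .
\end{align}
It is also the operator norm of $P_x-P_y$.

The next proposition says that the average of $S^2$ over pairs of points at distance at most $\epsilon$ is $O(\epsilon)$. This is the order for two crossing hyperplanes. It is an integrated counterpart of the pointwise decay of the tilt in \cite[5.7]{B}; for $n=1$, compare also the inequalities of Serre, \cite{Se}, for positive tensors with controlled divergence.

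\begin{Pro}\label{p:angle}
Let $\mu$ be the weight of an integral $n$-varifold in $B_{2r}$ with mean curvature $H\in L^2(\mu)$, and suppose that $\mu(B_s(x)\cap B_{2r})\leq\Lambda\,s^n$ for all $x$ and $s$. There is $C=C(n,\Lambda)$ so that, for $0<\epsilon\leq r$,
\begin{align}\label{e:angle}
\int_{B_r}\!\int_{B_r}k_\epsilon(x-y)\,S^2(x,y)\,d\mu\,d\mu\leq C\left(r^{n-1}+r\int_{B_{2r}}|H|^2\,d\mu\right)\, .
\end{align}
\end{Pro}

\begin{proof}
By scaling, we can take $r=1$. All $\mu$ integrals are over $B_2$, and $\|\cdot\|$ is the norm in $L^2(\mu)$. Let $\eta$ be the square of a cutoff that is one on $B_1$ and has compact support in $B_2$. In particular, $|\nabla\eta|\leq C\sqrt\eta$. With $V=\eta\,H+P\,\nabla\eta$, equation \eqr{e:firstvar} gives, for all $C^1$ vector fields $Y$,
\begin{align}\label{e:V}
\int\eta\,\dv_PY\,d\mu=-\int\langle V,Y\rangle\,d\mu\, .
\end{align}
Fix $\epsilon_0\in(0,1)$ and define
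\begin{align}
A(\epsilon)=\iint k_\epsilon(x-y)\,S^2\,\eta(x)\,\eta(y)\,d\mu\,d\mu\, ,\qquad M=1+\sup_{\epsilon_0\leq\epsilon\leq1}A(\epsilon)<\infty\, .
\end{align}
It suffices to prove that $M\leq C\,(1+\|H\|^2)$ with $C$ independent of $\epsilon_0$.

Fix $\epsilon\in[\epsilon_0,1]$ and write $z=y-x$ and $\varrho=\sqrt{\epsilon^2+|z|^2}$. For $x\in B_2$, the area bound gives
\begin{align}\label{e:riesz}
\int\left(\varrho^{1-n}+\varrho^{\frac12-n}\right)d\mu(y)\leq C\, .
\end{align}
We will use the functions
\begin{align}
J(x)=\int|H(y)|\,\varrho^{1-n}\,d\mu(y)\, ,\qquad T(x)=\int S(x,y)\,\varrho^{-n}\,\eta(y)\,d\mu(y)\, .
\end{align}
By \eqr{e:riesz} and the Cauchy-Schwarz inequality, $\|J\|\leq C\,\|H\|$ and $T^2\leq C\int S^2\,\varrho^{-n-\frac12}\,\eta\,d\mu$. Furthermore,
\begin{align}
\varrho^{-n-\frac12}\leq C+C\int_\epsilon^1s^{-\frac12}\,k_s(z)\,ds\, .
\end{align}
This is clear for $\varrho\geq\frac12$, and otherwise it follows by integrating over $\varrho\leq s\leq2\varrho$. Therefore,
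\begin{align}\label{e:T}
\int\eta\,T^2\,d\mu\leq C\,M\, .
\end{align}

\vskip1mm
\noindent\emph{Step 1: Bounding $A$ by the first variation.} Set $w=\chi_\epsilon*(\eta\,\mu)$ and $N=\chi_\epsilon*(\eta\,\nu\otimes\nu\,\mu)$, so that $A(\epsilon)=\int(w^2-|N|^2)\,dx$. Let $f$ be the Newtonian potential with $\Delta f=w$. Since $w$ has compact support, integration by parts gives $\int|\nabla^2f|^2=\int w^2$. Using $-|N|^2\leq|\nabla^2f|^2-2\,\langle N,\nabla^2f\rangle$, we get
\begin{align}
A(\epsilon)\leq2\int\left(w\,\Delta f-\langle N,\nabla^2f\rangle\right)dx=2\int\eta\,\dv_P\nabla(\chi_\epsilon*f)\,d\mu\, .
\end{align}
Since $k_\epsilon$ is radial, $\nabla(\chi_\epsilon*f)(x)=-\int g\,z\,\eta(y)\,d\mu(y)$, where
\begin{align}
0\leq g=\frac{1}{|\partial B_1|\,|z|^{n+1}}\int_{B_{|z|}}k_\epsilon\leq C\,\varrho^{-n-1}\, .
\end{align}
Thus, \eqr{e:V} gives $A(\epsilon)\leq2\,A_1+2\,A_2$, with
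\begin{align}
A_1&=\iint g\,\langle z,P_x\nabla\eta(x)\rangle\,\eta(y)\,d\mu\,d\mu\, ,\\
A_2&=\iint g\,\langle z,H(x)\rangle\,\eta(x)\,\eta(y)\,d\mu\,d\mu\, .
\end{align}
Taking absolute values here would lose a factor of $\log\frac1\epsilon$ in each term. The next two steps avoid this loss.

\vskip1mm
\noindent\emph{Step 2: The tangential term.} Exchanging $x$ and $y$ changes the sign of $z$, so
\begin{align}
2\,A_1=\iint g\,\langle z,\eta(y)\,P_x\nabla\eta(x)-\eta(x)\,P_y\nabla\eta(y)\rangle\,d\mu\,d\mu\, .
\end{align}
The second vector in the inner product has length at most $S\,|\nabla\eta(x)|\,\eta(y)+C\,|z|$. By \eqr{e:riesz} and \eqr{e:T},
\begin{align}\label{e:A1}
|A_1|\leq C+C\int|\nabla\eta|\,T\,d\mu\leq C\sqrt M\, .
\end{align}

\vskip1mm
\noindent\emph{Step 3: The normal term.} By (B1), we have $|A_2|\leq C\int\eta\,|H|\,W\,d\mu$, where
\begin{align}
W(x)=\int|\langle z,\nu_x\rangle|\,\varrho^{-n-1}\,\eta(y)\,d\mu(y)\, .
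\end{align}
Fix $x$ and differentiate in $y$. For any exponent $\alpha$,
\begin{align}\label{e:divz}
\dv_P\left(\varrho^{-\alpha}z\right)=(n-\alpha)\,\varrho^{-\alpha}+\alpha\left(\epsilon^2+\langle z,\nu_y\rangle^2\right)\varrho^{-\alpha-2}\, .
\end{align}
Using $Y=\varrho^{-n}z$ in \eqr{e:V}, as in the proof of the monotonicity formula for varifolds, gives
\begin{align}\label{e:E}
E(x):=\int\left(\epsilon^2+\langle z,\nu_y\rangle^2\right)\varrho^{-n-2}\,\eta(y)\,d\mu(y)\leq C\,(1+J(x))\, .
\end{align}
Next, let $\ell=\sqrt{\delta^2+\langle z,\nu_x\rangle^2}-\delta$ for $\delta>0$. Then $0\leq\ell\leq\varrho$ and $|P_y\nabla\ell|\leq S$. By \eqr{e:divz}, the vector field $Y=\ell\,\varrho^{-n-1}z$ has $|Y|\leq\varrho^{1-n}$ and
\begin{align}
\ell\,\varrho^{-n-1}\leq-\dv_PY+(n+1)\left(\epsilon^2+\langle z,\nu_y\rangle^2\right)\varrho^{-n-2}+S\,\varrho^{-n}\, .
\end{align}
Integrate this against $\eta\,d\mu$, use \eqr{e:V} and \eqr{e:E}, and let $\delta\to0$. The result is that $W\leq C\,(1+J)+T$. Consequently,
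\begin{align}\label{e:A2}
|A_2|\leq C\,\|H\|\left(1+\|H\|+\sqrt M\right)\, .
\end{align}

Combining \eqr{e:A1} and \eqr{e:A2} and taking the supremum over $\epsilon$ gives
\begin{align}
M\leq C\,(1+\|H\|)\left(\|H\|+\sqrt M\right)\, .
\end{align}
Since $M$ is finite, we can absorb $\sqrt M$ to get $M\leq C\,(1+\|H\|^2)$.
\end{proof}

For two varifolds, the part of the integral in \eqr{e:angle} that pairs one with the other concentrates on their intersection as $\epsilon\to0$. This gives:

\begin{Cor}\label{c:cross}
Let $\mu^1$ and $\mu^2$ be the weights of integral $n$-varifolds in $B_3$ with mean curvatures $H^i\in L^2(\mu^i)$ and with the area bound in \eqr{e:area}. Set $K=\spt\mu^1\cap\spt\mu^2\cap\bar B_1$ and
\begin{align}\label{e:beta}
\beta_\epsilon=\int_{B_1}\!\int_{B_1}k_\epsilon(x-y)\,S^2(x,y)\,d\mu^1(x)\,d\mu^2(y)\, .
\end{align}
There is $C=C(n,\Lambda)$ so that
\begin{align}
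\sup_{0<\epsilon\leq1}\beta_\epsilon&\leq C\left(1+\int_{B_3}|H^1|^2\,d\mu^1+\int_{B_3}|H^2|^2\,d\mu^2\right)\, ,\label{e:dominate}\\
\limsup_{\epsilon\to0}\beta_\epsilon&\leq C\,\cH^{n-1}(K)\, .\label{e:limsup}
\end{align}
\end{Cor}

\begin{proof}
The sum $\mu=\mu^1+\mu^2$ is the weight of an integral varifold whose tangent plane agrees $\mu^i$-almost everywhere with that of $\mu^i$. Its mean curvature is given by $H\mu=H^1\mu^1+H^2\mu^2$, so $\int|H|^2\,d\mu\leq\sum_i\int|H^i|^2\,d\mu^i$. Proposition \ref{p:angle} with $r=\frac32$ gives \eqr{e:dominate}.

For \eqr{e:limsup}, we can assume that $\cH^{n-1}(K)<\infty$. Given a small $\delta>0$, cover the compact set $K$ by finitely many open balls $B_{r_j}(x_j)$, centered on $K$, with
\begin{align}\label{e:cover}
r_j\leq C\,\delta\quad\text{ and }\quad\sum_jr_j^{n-1}\leq C\left(\cH^{n-1}(K)+\delta\right)\, .
\end{align}
Round each radius up to a power of two, keep a maximal disjoint family among the balls of each radius, and triple these. The new balls still cover $K$ and satisfy \eqr{e:cover}. Their doubles have bounded overlap for each fixed radius, so summing a geometric series gives $\sum_jr_j\,{\bf 1}_{B_{2r_j}(x_j)}\leq C\,\delta$.

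By compactness, once $\epsilon$ is small, any two points $x\in\spt\mu^1\cap\bar B_1$ and $y\in\spt\mu^2\cap\bar B_1$ with $|x-y|\leq2\epsilon$ lie in a common ball of the cover. If $K$ is empty, then there are no such pairs. Applying Proposition \ref{p:angle} on each ball, we find that
\begin{align}
\limsup_{\epsilon\to0}\beta_\epsilon\leq C\left(\cH^{n-1}(K)+\delta+\delta\int_{B_3}|H|^2\,d\mu\right)\, .
\end{align}
Now let $\delta\to0$.
\end{proof}

\section{The lower bound for the intersection}\label{s:lower}

We can now prove the analog of \eqr{e:model} for Brakke flows. All of the results in the introduction follow from it.

\begin{Thm}\label{t:lower}
Let $\cM^1$ and $\cM^2$ be $\Lambda$-normalized and let $0<\rho\leq\frac1{100}$. For $i=1,2$, suppose that $X_i=(x_i,\tau_i)\in\spt\cM^i$ has $|x_i|\leq\rho$ and $0\leq\tau_i\leq\rho^2$, and let $p^i$ be a kernel from $X_i$ given by Lemma \ref{l:kernel}. There is $C=C(n,\Lambda)$ so that, for almost every $\tau\in(3\rho^2,1)$,
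\begin{align}\label{e:lower}
I_1\left(p^1_\tau-p^2_\tau,\tau\right)\leq C\,\rho+C\int_{2\rho^2}^\tau s^{-\frac n2}\,\cH^{n-1}\left(Z_s\cap\bar B_1\right)ds\, .
\end{align}
\end{Thm}

\begin{proof}
Let $\epsilon\leq\rho$ run through a sequence going to zero, and set $R=1+2\epsilon$. For $\tau\in(2\rho^2,1)$, define
\begin{align}
w^i=\chi_\epsilon*p^i_\tau\, ,\quad N^i=\chi_\epsilon*(\nu\otimes\nu\,p^i_\tau)\, ,\quad w=w^1-w^2\, ,\quad N=N^1-N^2\, .
\end{align}
These are supported in $\bar B_{1+\epsilon}$. Write $I(\tau)=I_R(w(\cdot,\tau),\tau)$.

Let $\Psi=\tau^{-\frac n2}\,\e^{-\frac{|x|^2}{5\tau}}$. Since $\frac\tau2\leq\tau-\tau_i\leq\tau$ and $(|x_i|+\epsilon)^2\leq2\tau$, we have
\begin{align}\label{e:Psi}
\Phi_{X_i}(y,\tau)\leq C\,\Psi(x,\tau)\ \text{ if }|x-y|\leq\epsilon\, ,\qquad\frac{\Psi^2}{\Phi}\leq C\,\tau^{-\frac n2}\,\e^{-\frac{3|x|^2}{20\tau}}\, .
\end{align}
In particular, $0\leq w^i\leq C\,\Psi\,m^i$, where $m^i$ is the convolution of $\chi_\epsilon$ with the restriction of $\mu^i_\tau$ to $B_1$. By \eqr{e:area}, we have $m^i\leq C/\epsilon$ and $\int_{B_s(x)}m^i\leq\Lambda\,s^n$ for all $x$ and $s$.

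\vskip1mm
\noindent\emph{Step 1: $I$ starts out small.} We claim that, for almost every $\tau\in(2\rho^2,1)$,
\begin{align}\label{e:start}
I(\tau)\leq C\sqrt\tau\, .
\end{align}
Let $v\in C^\infty_c(B_R)$ have $\int|\nabla v|^2\,\Phi\leq1$, and let $\bar v$ be its average over $\RR^{n+1}$ for the weight $\Phi$. The Gaussian Poincar\'e inequality gives $\int(v-\bar v)^2\,\Phi\leq2\tau$.

We use the trace inequality of Meyers and Ziemer, \cite{MZ}: if a measure $m$ on $\RR^{n+1}$ has $m(B_s(x))\leq\Lambda\,s^n$ for all balls, then $\int|f|\,dm\leq C_n\,\Lambda\int|\nabla f|\,dx$ for smooth $f$ with compact support. By cutting off, it applies to $f=(v-\bar v)\,\Psi$. Together with the Cauchy-Schwarz inequality and \eqr{e:Psi}, it gives
\begin{align}\label{e:trace}
\int|v-\bar v|\,w^i\leq C\int\left(|\nabla v|+\frac{|x|}{\tau}\,|v-\bar v|\right)\Psi\leq C\left(\int\left(1+\frac{|x|^2}{\tau}\right)\frac{\Psi^2}{\Phi}\right)^{\frac12}\leq C\,\tau^{\frac14}\, .
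\end{align}
The ordinary Poincar\'e inequality on $B_R$ and the lower bound for $\Phi$ on $B_R$ give $|\bar v|\leq C\,\tau^{-\frac{n+1}2}\,\e^{\frac{R^2}{8\tau}}$. On the other hand, $|\int w|\leq C\,\e^{-\frac1{5\tau}}$ by \eqr{e:mass}. Since $\frac{R^2}8<\frac17$, we get $|\bar v\int w|\leq C\,\tau^{\frac14}$. This and \eqr{e:trace} prove \eqr{e:start}.

\vskip1mm
\noindent\emph{Step 2: Applying the growth bound.} We claim that, for almost all $\sigma<\tau$ in $(2\rho^2,1)$,
\begin{align}\label{e:integrated}
I(\tau)\leq I(\sigma)+\int_\sigma^\tau\!\!\int\frac{|N|^2-w^2}{\Phi}\,dx\,ds+C_\rho\,\epsilon^{\frac1{n+2}}\, ,
\end{align}
where $C_\rho$ depends on $n$, $\Lambda$ and $\rho$, but not on $\epsilon$.

By \eqr{e:kerneleq}, the pair $(w,N)$ satisfies \eqr{e:FP} with $F=\chi_\epsilon*(\kappa^2-\kappa^1)$. Mollify in time at a small scale $\delta$. This gives smooth $w_\delta$, $N_\delta$, $F_\delta$ that satisfy \eqr{e:FP} on $[\sigma,\tau]$. The function $F_\delta$ is supported within distance $3\epsilon$ of $\partial B_R$, and $\iint|F_\delta|\leq2$.

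At each time, $\int|w_\delta|\leq2$ and $|w_\delta|\leq C_\rho/\epsilon$. Hence, $\|w_\delta\|_{L^{n+2}}\leq C_\rho\,\epsilon^{-1+\frac1{n+2}}$. The $W^{2,n+2}$ estimate for the Dirichlet problem \eqr{e:potential} and the Sobolev embedding in dimension $n+1$ give the same bound for $\sup|\nabla\phi|$, where $\phi$ is the potential of $w_\delta$. As $\phi$ vanishes on $\partial B_R$, it follows that $|\phi|\leq C_\rho\,\epsilon^{\frac1{n+2}}$ on the support of $F_\delta$.

Integrating Lemma \ref{l:growth} now gives \eqr{e:integrated} for $(w_\delta,N_\delta)$. As $\delta\to0$, this pair converges to $(w,N)$ in $L^2$ of space-time, and $w_\delta\to w$ in $L^2(B_R)$ at almost every time. This proves \eqr{e:integrated}.

\vskip1mm
\noindent\emph{Step 3: Only the intersection contributes.} Since $p^i\geq0$ and $|\nu\otimes\nu|=1$, we have $|N^i|\leq w^i$. Therefore, at each point $\xi$,
\begin{align}
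|N|^2-w^2&\leq2\left(w^1\,w^2-\langle N^1,N^2\rangle\right)\\
&=2\iint\chi_\epsilon(\xi-x)\,\chi_\epsilon(\xi-y)\,S^2(x,y)\,dp^1_s(x)\,dp^2_s(y)\, .\notag
\end{align}
Divide by $\Phi(\xi,s)$, use $p^i_s\leq\Phi_{X_i}\,\mu^i_s$ and \eqr{e:Psi}, and integrate in $\xi$. This gives
\begin{align}\label{e:source}
\int\frac{|N|^2-w^2}{\Phi}\,d\xi\leq C\,s^{-\frac n2}\,\beta_\epsilon(s)\, ,
\end{align}
where $\beta_\epsilon(s)$ is given by \eqr{e:beta} for the slices $\mu^1_s$ and $\mu^2_s$. Choosing $\sigma\in(2\rho^2,3\rho^2)$ and combining \eqr{e:start}, \eqr{e:integrated} and \eqr{e:source}, we get
\begin{align}\label{e:almost}
I(\tau)\leq C\,\rho+C\int_{2\rho^2}^\tau s^{-\frac n2}\,\beta_\epsilon(s)\,ds+C_\rho\,\epsilon^{\frac1{n+2}}\, .
\end{align}

Finally, let $\epsilon\to0$. For each $v\in C^\infty_c(B_1)$, we have $\int v\,w\to\int v\,d(p^1_\tau-p^2_\tau)$. Thus, the left side of \eqr{e:lower} is at most $\liminf I(\tau)$. By \eqr{e:dominate}, the functions $\beta_\epsilon(s)$ are bounded by a single integrable function of $s$. Fatou's lemma and \eqr{e:limsup} then turn \eqr{e:almost} into \eqr{e:lower}.
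\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stable}]
Translate and rescale so that $X$ is the origin and $r=1$. By (B3), all of the flows are $\Lambda$-normalized for one $\Lambda$.

Given $\rho>0$, (B3) shows that $\mu^i_\tau(B_\rho)>0$ for all small $\tau>0$. Hence, for large $j$, the support of $\cM^i_j$ has a point with $|x|\leq\rho$ and $0\leq\tau\leq\rho^2$. By \eqr{e:small}, we can therefore choose $\rho_j\to0$ so slowly that there are such points $X_{i,j}$ for $\rho=\rho_j$ and
\begin{align}
\rho_j^{-n}\int_0^1\cH^{n-1}\left(Z_{j,s}\cap\bar B_1\right)ds\to0\, .
\end{align}
Let $p^{i,j}$ be kernels on $\cM^i_j$ from these points. For almost every $\tau\in(0,1)$, the measures $\mu^i_{j,\tau}$ converge to $\mu^i_\tau$, the bound \eqr{e:mass} holds for all large $j$, and Theorem \ref{t:lower} gives
\begin{align}\label{e:tozero}
I_1\left(p^{1,j}_\tau-p^{2,j}_\tau,\tau\right)\to0\, .
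\end{align}

Fix such a $\tau$ and pass to a subsequence so that $p^{i,j}_\tau$ converges weakly to a measure $q^i$ on $\bar B_1$. Then
\begin{align}
q^i\leq\Phi\,\mu^i_\tau\quad\text{ and }\quad q^i(\bar B_1)\geq1-C\,\e^{-\frac1{5\tau}}\, .
\end{align}
By \eqr{e:tozero}, $q^1=q^2$ on $B_1$, so $q^1\leq\Phi\,(\mu^1_\tau\wedge\mu^2_\tau)$ there. Since $q^1(\partial B_1)\leq C\,\tau^{-\frac n2}\,\e^{-\frac1{4\tau}}\leq C\,\e^{-\frac1{5\tau}}$, this gives \eqr{e:overlap}. The last claim follows because $\mu^1_\tau\wedge\mu^2_\tau$ is carried by $Z_\tau$ and is absolutely continuous with respect to $\cH^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that the supports have a common point. The constant sequences $\cM^i_j=\cM^i$ satisfy \eqr{e:small} there for small $r$. Theorem \ref{t:stable} gives $\cH^n(Z_t)>0$ for a set of times of positive measure, contradicting the hypothesis.
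\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:regular} and \ref{c:density}]
For the first, apply Theorem \ref{t:main} on $B_r(x_0)\times(t_0-r^2,t_0]$ with $r$ small. It gives $\cH^{n-1}(Z_t\cap B_r(x_0))>0$ for a set of times of positive measure. At almost all of these times, the two singular sets cannot cover $Z_t\cap B_r(x_0)$.

For the second, tangent flows and blow-downs are integral Brakke flows that are self-similar for negative times; see \cite{Wh}. They are non-zero by (B2) and (B3), so the space-time origin lies in both supports. If \eqr{e:density} failed, then a subsequence of the rescalings would satisfy \eqr{e:small} with $r=1$. By Theorem \ref{t:stable}, the two limits would meet in a set of positive $\cH^n$ measure at some negative time. By self-similarity they would do so at time $-1$, which was excluded.
\end{proof}

\subsection{Sharpness of Theorems \ref{t:main} and \ref{t:stable}}

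Two distinct static hyperplanes through the origin meet in a set that has locally finite $\cH^{n-1}$ measure, and zero $\cH^s$ measure for every $s>n-1$. Thus, the size condition in Theorem \ref{t:main} cannot be relaxed. Two parallel hyperplanes whose distance goes to zero show that the leading constant $1$ in \eqr{e:overlap} is optimal.

The flows must be hypersurfaces. The static planes $\RR^2\times\{0\}$ and $\{0\}\times\RR^2$ in $\RR^4$ meet in exactly one point.

Finally, it is not enough to assume that the intersection is small at a single time, even if one asks only for disjointness afterwards. Lee and Payne, \cite{LP}, give a Brakke flow with a conical singularity that meets a smooth flow in a zero-dimensional set at the singular time and in a set of higher dimension later.

\end{document}
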